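\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[]{The Two Hyperplane Conjecture fails and Hot Spots avoid the tips (in high dimensions)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As part of a program for the Hot Spots conjecture, Jerison conjectured that a least area surface bisecting a symmetric convex body is a graph, and that it is trapped between two parallel hyperplanes which cut off a universal fraction of the volume. We disprove both statements in all large dimensions. The same bodies disprove them for the nodal set of the first Neumann eigenfunction. We also construct a convex polytope whose first Neumann eigenfunction vanishes at every vertex. On the positive side, we extend to all dimensions Steinerberger's theorem that the hot spots of a long convex domain lie near its tips. For symmetric domains the constant has the optimal order in the dimension.
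\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction.}
Let $\Omega\subset\R^n$ be a bounded convex domain. A \emph{first eigenfunction} is a nonzero solution of
$$-\Delta\phi=\mu\phi\quad\mbox{in }\Omega,\qquad \partial_\nu\phi=0\quad\mbox{on }\partial\Omega,$$
where $\mu$ is the smallest positive eigenvalue. The picture behind Rauch's Hot Spots conjecture is that $\phi$ resembles a linear function. For long planar domains this is accurate: the nodal line cuts straight across \cite{J00}, and Steinerberger \cite{St} showed that the extrema lie within a bounded number of inradii of the two tips.

Jerison \cite{J19} proposed a version of this picture for all dimensions, starting from its isoperimetric counterpart. Call $E\subset\Omega$ a \emph{bisector} if it minimizes the perimeter inside $\Omega$ among sets of volume $|\Omega|/2$. In its dimension-free form, his \emph{Two Hyperplane Conjecture} asks for a universal $b>0$ such that, whenever $\Omega=-\Omega$ and $E$ is a bisector, some half-space $H$ satisfies
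$$H\cap\Omega\subset E,\qquad (-H)\cap\Omega\subset\Omega\setminus E,\qquad |H\cap\Omega|\geq b|\Omega|.$$
This is a strong form of the hyperplane conjecture of Kannan, Lov\'asz \& Simonovits \cite{KLS}. He also conjectured that the boundary of $E$, like the level sets of $\phi$, is a Lipschitz graph. Call $E$ a \emph{subgraph} if, after a rotation and up to null sets, $E=\Omega\cap\{x_n<\psi(x_1,\dots,x_{n-1})\}$ with $\psi$ continuous.

\begin{theorem}
There is $c>0$ such that in every sufficiently large dimension $n$ there is a bounded convex domain $\Omega=-\Omega\subset\R^n$ with the following property. Let $E$ be any bisector, or let $E=\{\phi>0\}$ for any first eigenfunction $\phi$. Then
\begin{enumerate}
\item every half-space $H$ with $H\cap\Omega\subset E$ satisfies $|H\cap\Omega|\leq e^{-cn}|\Omega|$, and
\item $E$ is not a subgraph in any direction.
\end{enumerate}
\end{theorem}

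In a suitable planar projection, the boundary of $E$ follows a double spiral (Fig. 1).

\begin{figure}[h!]
\begin{tikzpicture}[scale=0.85]
\draw[ultra thick] (0,0) circle (2.4cm);
\filldraw[fill=gray!25] (0,0) circle (0.4cm);
\draw[thick] (-0.4,0)--(0.4,0);
\draw[thick,domain=0:450,samples=150] plot ({0.4*exp(\x/251.2)*cos(\x)},{0.4*exp(\x/251.2)*sin(\x)});
\draw[thick,domain=0:450,samples=150] plot ({-0.4*exp(\x/251.2)*cos(\x)},{-0.4*exp(\x/251.2)*sin(\x)});
\node at (0,-1.75) {$E$};
\node at (0,1.75) {$\Omega\setminus E$};
\end{tikzpicture}
\caption{A schematic projection. Nearly all of the volume lies above the shaded disk.}
\end{figure}

Without central symmetry, a nodal domain need not contain any cap at all, and the tips can be as far from hot or cold as possible.

\begin{theorem}
In some dimension there is a convex polytope $\Omega$ such that $\mu$ is simple and $\phi$ vanishes at every vertex. Moreover, $\phi$ changes sign in every open half-space that meets $\Omega$.
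\end{theorem}

The linear picture does survive when the domain is long compared to the dimension.

\begin{theorem}
Let $\Omega\subset\R\times B^{n-1}(0,r)$ be a convex domain whose projection to the first axis is $(a,b)$. Let $x$ be a global maximum or minimum of a first eigenfunction $\phi$, and put $L=\min(x_1-a,\,b-x_1)$. Then $L\leq4(n+1)^{3/2}r$. If $|\phi(x)|=\|\phi\|_\infty$, which is automatic for centrally symmetric $\Omega$, then
$$L\leq 2(n+1)r.$$
For all large $n$ there are centrally symmetric examples with $L\geq nr/30$.
\end{theorem}

In the plane one can take $r$ comparable to the inradius, which gives back \cite{St}.

\subsection{Related results}
After work of Ba\~nuelos \& Burdzy \cite{BB}, Jerison \& Nadirashvili \cite{JN}, Judge \& Mondal \cite{JM} and others, a recent preprint \cite{OAI} proves the Hot Spots conjecture for smooth simply connected planar domains. See \cite{Ba} for Lipschitz domains, and \cite{DJY} for an independent treatment of $\max|\phi|$ on convex ones. Atar \& Burdzy \cite{AB} found a starlike counterexample in $\R^3$. For isoperimetric sets in convex domains, the basic structural result is the connectivity theorem of Sternberg \& Zumbrun \cite{SZ}.

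The closest earlier work is that of de Dios Pont \cite{dDP}, who constructed convex domains of large dimension with interior hot spots. His domains are symmetric in every coordinate and their nodal set is a hyperplane, so they leave the questions above open. We borrow two ideas from him: a log-concave weight can be simulated by extra dimensions, and in regions of negligible mass the eigenfunction is transported along gradient lines of the weight. That gradient lines of a planar convex function can spiral is known from Daniilidis, Ley \& Sabourau \cite{DLS}, and the convexification we use goes back to Fenchel \cite{Fe}. The proof of Theorem 3 follows the two-step scheme of \cite{St}.

\section{Proofs}

\subsection{Outline.}
The domains in Theorem 1 are
\begin{equation}\label{body}
\Omega=\left\{(x,w)\in K\times\R^m:|w|<\eps h(x)\right\},\qquad n=m+2.
\end{equation}
Here $K\subset\R^2$ is convex and $h$ is concave, equal to $1$ on the unit disk $D$, with spiraling gradient lines outside $D$. We fix $h$, then take $m$ large, then take $\eps$ small. As $\eps\to0$, both problems become planar problems with weight $h^m$. As $m\to\infty$, the mass concentrates on $D$, where the interface is a diameter. Outside $D$ the interface must follow gradient lines. This gives (1). For (2) we must also exclude directions nearly parallel to $\R^m$, which requires computing the tilt of the interface to order $\eps$.

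For Theorem 2 we use thin fibers whose widths are affine functions on a tetrahedron. Every vertex then lies above one of four points, and a single parameter moves the nodal set across all four at once.

\subsection{A Geometric Lemma}
Given $K$ and $h$ as below, write $A=K\setminus\overline D$. Let $\Phi:\overline K\to\overline D$ be the identity on $\overline D$, and let it send any other point to the place where its gradient line meets $\partial D$. For a unit vector $e$ put $F_e=\{x\in K:\Phi(x)\cdot e>0\}$.

\begin{lemma}
There are a bounded convex domain $K=-K\supset\overline D$, an even concave function $h:\overline K\to[1/2,1]$, and $\delta>0$ with the following properties. The function $h$ equals $1$ on $\overline D$ and $1/2$ on $\partial K$. Its restriction to $\overline A$ is smooth with $\nabla h\neq0$. The tangent of every gradient line turns by more than $2\pi$. Finally, if $F\subset K$ and $|F\triangle F_e|<\delta$ for some $e$, then for every unit vector $a$
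\begin{enumerate}
\item[(a)] both $F$ and $K\setminus F$ meet $\{a\cdot x>2\}$ in positive measure, and
\item[(b)] the distributional inequality $\partial_a\one_F\leq0$ fails in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth with $\chi=0$ near $0$, $\chi=1$ on $[1,\infty)$ and $0\leq\chi'\leq2$. Set
$$p(t,\theta)=e^t\left(1+\tfrac1{10}\chi(t)\cos\left(2\theta-\tfrac t5\right)\right),\qquad0\leq t\leq100.$$
Then $p_t>0$ and $p+p_{\theta\theta}>0$. Hence the $p(t,\cdot)$ are support functions of nested, symmetric, positively curved ovals, the first of which is $\partial D$. Let the last one be $\partial K$. With $\mathbf n=(\cos\theta,\sin\theta)$, the formula $x=p\,\mathbf n+p_\theta\,\mathbf n^\perp$ defines smooth coordinates $(t,\theta)$ on $\overline A$.

The Hessian of $t(x)$ is positive on $(\nabla t)^\perp$. So $G=e^{\Lambda t}-1$ has positive definite Hessian on $\overline A$ for large $\Lambda$. Extended by $0$ to $D$ it is convex, and we take $h=1-G/(2\max G)$.

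A gradient line has tangent $\pm\mathbf n$ and satisfies $d\theta/dt=-p_{t\theta}/(p+p_{\theta\theta})$. For $t\geq1$, put $\beta=\theta-t/10$ and $p_0=1+\frac1{10}\cos2\beta$. The equation becomes
$$\frac{d\beta}{dt}=-\frac{p_0'+p_0/10}{p_0+p_0''}.$$
The numerator is $\pi$-periodic, positive at $0$ and negative at $\pi/4$. Thus $|\beta(100)-\beta(1)|\leq\pi$, and $\theta(100)-\theta(1)\geq9.9-\pi>2\pi$.

In particular, every gradient line contains a point with $t>1$ and $\mathbf n=a$. There $a\cdot x=p>2$. The lines ending at $e$ and $-e$ give (a) for $F_e$. The boundary of $F_e$ in $A$ consists of two gradient lines, along which the outer normal takes every direction. This gives (b) for $F_e$. The failure of (a) or (b) is preserved under $L^1$ limits of $F$ and limits of $a$, so compactness yields $\delta$.
\end{proof}

\subsection{A Gradient Estimate.}
Write $q(f,g)=\int_\Omega(\nabla f\cdot\nabla g-\mu fg)$ and $q(f)=q(f,f)$. Then $q(\phi,\cdot)=0$. On functions of mean zero $q\geq0$, with equality only for first eigenfunctions and $0$. Let $P_t$ be the Neumann heat semigroup. We use two standard facts about bounded convex domains. First, $\phi\in H^2$ and $\int|D^2\phi|^2\leq\int(\Delta\phi)^2$, see \cite[Chapter 3]{Gr}. Second, $|\nabla P_tf|\leq P_t|\nabla f|$, see \cite{WY}.

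The next estimate is classical for smooth domains \cite{PP}, and is proved in \cite{DJY} for all planar convex ones.

\begin{lemma}
On every bounded convex domain, $|\nabla\phi|^2+\mu\phi^2\leq\mu\|\phi\|_\infty^2$.
\end{lemma}

\begin{proof}
Scale so that $\mu=1$. The function $f=|\nabla\phi|\in H^1$ satisfies $f\leq e^tP_tf$. Hence it is bounded, and $q(f,\eta)\leq0$ for $\eta\geq0$. Let $M>\|\phi\|_\infty$, $g=\sqrt{M^2-\phi^2}$ and $k=f/g$. The equation for $\phi$ gives $q(g,\eta)=\int M^2g^{-1}(k^2-1)\eta$. For $\eta=(k-1)_+$ we obtain
$$\int g^2|\nabla\eta|^2=q(f,g\eta)-q(g,f\eta)\leq-\int M^2k(k^2-1)\eta.$$
So $k\leq1$. Now let $M\to\|\phi\|_\infty$.
\end{proof}

\begin{lemma}
Let $\Omega_1\subset\R^j\times\R^m$ be a bounded convex domain with marginal density $\rho$ on $\R^j$. Let $\phi_\eps$ be first eigenfunctions of $\{(x,\eps y):(x,y)\in\Omega_1\}$ with $\|\phi_\eps\|_\infty=1$. Along a subsequence of any sequence $\eps\to0$, the functions $\phi_\eps(x,\eps y)$ converge uniformly to a function $U(x)$ with $\|U\|_\infty=1$ and $\int U\rho=0$. For some $\lambda$, the function $U$ is $\sqrt\lambda$-Lipschitz and
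\begin{equation}\label{weak}
\int\nabla U\cdot\nabla\eta\,\rho=\lambda\int U\eta\,\rho\qquad\mbox{for all Lipschitz }\eta.
\end{equation}
Also $\lambda\int\eta^2\rho\leq\int|\nabla\eta|^2\rho$ whenever $\int\eta\rho=0$. The same holds if $\Omega_1$ is replaced by a sequence of convex domains converging to it.
\end{lemma}

\begin{proof}
Test functions depending only on $x$ bound the eigenvalues from above, and we let $\lambda$ be a limit point. By Lemma 2 the functions $\phi_\eps(x,\eps y)$ are uniformly Lipschitz, with $y$-derivatives $O(\eps)$. Along a subsequence they converge uniformly and their gradients converge weak-$*$. Pass to the limit in the equation tested against $\eta(x)$.
\end{proof}

\subsection{Isoperimetric ingredients.}
Let $\rho$ be the probability density on $K$ proportional to $h^m$. A \emph{weighted bisector} is a set $F\subset K$ of $\rho$-measure $1/2$ minimizing $\mathrm{Per}_\rho(F)=\int_{K\cap\partial^*F}\rho\,ds$. Call the minimum $I$. We use three known facts.

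First, the isoperimetric profile of a log-concave measure is concave \cite{SZ,Mi}. So every $F'\subset K$ of $\rho$-measure $v$ satisfies
\begin{equation}\label{profile}
\mathrm{Per}_\rho(F')\geq I\left(1-|2v-1|\right).
\end{equation}
Second, since $\rho$ is positive and Lipschitz, the boundary in $K$ of a weighted bisector is a properly embedded one-dimensional $C^1$ manifold. It is smooth off $\partial D$, and there it has constant weighted curvature \cite{Mo}. Third, Reshetnyak's continuity theorem says that if vector measures $\nu_k\sigma_k$ with $|\nu_k|=1$ converge weakly to $\nu\sigma$ and the total masses converge, then $\int\Theta(x,\nu_k)\,d\sigma_k\to\int\Theta(x,\nu)\,d\sigma$ for bounded continuous $\Theta$ \cite[Theorem 2.39]{AFP}.

\begin{lemma}
For large $m$, every weighted bisector satisfies $|F\triangle F_e|<\delta$ for some $e$.
\end{lemma}

\begin{proof}
Take weighted bisectors $F_m$ with $m\to\infty$, and use the unnormalized weight $h^m$, which tends to $\one_{\overline D}$. A line through $0$ bisects the mass, so the weighted length of $\partial F_m$ is at most $2+o(1)$. The bisectors of $D$ are the half-disks. Hence, along a subsequence, $F_m\cap D$ converges to a half-disk $\{x\cdot e>0\}$, bounded by a diameter $S$. By lower semicontinuity,
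\begin{equation}\label{noexcess}
\int_{(K\cap\partial F_m)\setminus N}h^m\,ds\to0\qquad\mbox{for every neighborhood $N$ of $\overline S$}.
\end{equation}
The first variation along a fixed vector field supported in $D$ shows that the weighted curvature $\kappa_m$ of $\partial F_m$ tends to $0$.

Let $x\in\partial F_m\cap A$. Follow the boundary curve $\gamma$ from $x$ by arclength, and let $\alpha$ be the angle from $\nabla h$ to $\gamma'$. Choose the direction so that $|\alpha(0)|\leq\pi/2$. The curvature of $\gamma$ is $m\nabla\log h\cdot(\gamma')^\perp\pm\kappa_m$. As long as $\gamma$ stays in $A$, therefore,
$$\alpha'=-m|\nabla\log h|\sin\alpha+O(1).$$
It follows that $|\alpha|\leq\pi/2$ and
$$|\alpha(s)|\leq\frac\pi2e^{-cms}+\frac Cm.$$
So $h$ increases along $\gamma$, and $\gamma$ reaches $\partial D$ after a bounded length. Since $\Phi$ is constant on gradient lines, $|(\Phi\circ\gamma)'|\leq C|\alpha|$. The point of arrival is thus within $O(1/m)$ of $\Phi(x)$.

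Fix a large $R$ and suppose $\mathrm{dist}(x,D)\geq R/m$. Then $|\alpha|\leq\pi/4$ on arrival. The curve continues into $D$ as an arc of curvature $|\kappa_m|=o(1)$ and length at least $1$. By \eqref{noexcess}, $\Phi(x)$ lies within $o(1)$ of an endpoint of $S$, uniformly in $x$. On the other hand, where $\mathrm{dist}(x,D)\leq R/m$ the weight $h^m$ is bounded below, and \eqref{noexcess} controls the Euclidean length.

We conclude that the Euclidean length of $\partial F_m$ tends to $0$ on compact subsets of $K\setminus\Phi^{-1}(\overline S)$. This open set has the two components $F_e$ and $F_{-e}$. Any $L^1$ limit of $\one_{F_m}$ is constant on each, and the constants can be read off in $D$. Hence $F_m\to F_e$.
\end{proof}

Now fix $m$ and use on \eqref{body} the coordinates $(x,z)\in K\times B^m$, where $w=\eps h(x)z$. Normalized volume becomes $\rho(x)\,dx\,dz$, with $dz$ the uniform probability measure on the unit ball. For a bisector $E_\eps$, let $\sigma_\eps$ be its perimeter measure in $\Omega$ divided by $|\Omega|$. Let $\nu=(\nu',\nu'')\in\R^2\times\R^m$ be its Euclidean outer normal.

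\begin{lemma}
We have $\int|\nu''|^2d\sigma_\eps\leq C_m\eps^2$. Along a subsequence of any sequence $\eps\to0$, the sets $E_\eps$ converge in $L^1(K\times B^m)$ to $F\times B^m$, where $F$ is a weighted bisector. With $\sigma=\rho\,ds\,dz$ on $(K\cap\partial F)\times B^m$, every bounded continuous $\Theta$ satisfies
\begin{equation}\label{resh}
\int\Theta(x,z,\nu)\,d\sigma_\eps\to\int\Theta\big(x,z,(\nu_F,0)\big)\,d\sigma.
\end{equation}
\end{lemma}

\begin{proof}
The part of $\Omega$ above a weighted bisector is a competitor, so $\sigma_\eps$ has mass at most $I$. For $f=\one_{E_\eps}(x,z)$ the chain rule gives
$$\rho\,D_zf=-\eps h\nu''\sigma_\eps,\qquad\rho\,D_xf=-\big(\nu'+\eps(z\cdot\nu'')\nabla h\big)\sigma_\eps.$$
Let $v(z)=\int f(x,z)\rho\,dx$, which has mean $1/2$. The $L^1$ Poincar\'e inequality on $B^m$ gives $\int|2v-1|\,dz\leq C_m\eps\int|\nu''|\,d\sigma_\eps$. Applying \eqref{profile} on each slice $z=\mathrm{const}$, we find
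$$\int|\nu'|\,d\sigma_\eps\geq I-C_m\eps\int|\nu''|\,d\sigma_\eps.$$
Since $|\nu''|^2\leq2(1-|\nu'|)$, we get $\int|\nu''|^2d\sigma_\eps\leq2C_m\eps\int|\nu''|\,d\sigma_\eps$. Cauchy--Schwarz proves the first claim. By compactness in $BV$, a subsequence of $f$ converges to a function $\one_F(x)$, where $F$ has measure $1/2$ and $\mathrm{Per}_\rho(F)\leq I$. So $F$ is a weighted bisector and the total masses converge. Reshetnyak's theorem gives \eqref{resh}.
\end{proof}

\subsection{Proof of Theorem 1.}
\begin{proof}
The domain \eqref{body} is convex and centrally symmetric.

\emph{Step 1: nodal domains.} Let $U_m$ be any limits from Lemma 3 with weight $h^m$, and let $m\to\infty$. Using a first eigenfunction of $D$ composed with $\Phi$ as test function, we see that $\limsup\lambda\leq\mu(D)$. So a subsequence converges uniformly to a Lipschitz function $U$ with $\|U\|_\infty=1$. Test \eqref{weak} with $\eta h^{-m}$, where $\eta\in C_c^\infty(A)$, and divide by $m$. The limit is $\nabla U\cdot\nabla h=0$ in $A$. Thus $U=U\circ\Phi$, and in particular $U\not\equiv0$ on $D$.

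Passing to the limit in \eqref{weak} with fixed $\eta$ shows that $U|_D$ is a Neumann eigenfunction of mean zero, with eigenvalue at most $\mu(D)$. It is therefore a first eigenfunction of the disk, and has the sign of $x\cdot e$ for some $e$. Hence $\{U_m>0\}\to F_e$.

Now fix any sufficiently large $m$. Every limit $U_m$ then satisfies $|\{U_m>0\}\triangle F_e|<\delta$ for some $e$. Its zero set is null, since it is a nontrivial solution of an elliptic equation with smooth coefficients in each of $D$ and $A$. Together with Lemmas 4 and 5 this shows the following for both kinds of sets in the theorem. Any sequence $E_\eps$ with $\eps\to0$ has a subsequence converging in $L^1(K\times B^m)$ to some $F\times B^m$, where $F$ satisfies (a) and (b).

\emph{Step 2: half-spaces.} By (a) and compactness, for small $\eps$ the complement of $E$ meets $\{\hat a\cdot x>2,\ \hat b\cdot z>1/2\}$ in positive measure, for all unit vectors $\hat a,\hat b$. Let $H=\{a\cdot x+b\cdot w>s\}$ satisfy $H\cap\Omega\subset E$ up to a null set. Since $h\geq1/2$, this forces $s\geq2|a|+\eps|b|/4$. Since $h\leq1$, a point of $H\cap\Omega$ then has $|x|>2$ or $b\cdot z>|b|/4$. Therefore
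$$\frac{|H\cap\Omega|}{|\Omega|}\leq\frac{|K|}\pi\Big(\max_{|x|\geq2}h\Big)^m+\Big(\frac{15}{16}\Big)^{m/2},$$
which proves (1).

\emph{Step 3: nodal domains are not subgraphs.} Subtract from $\phi$ its average over rotations of $w$. The difference solves the same equation and has mean zero on each fiber. If nonzero, it has Rayleigh quotient at least $\mu(B^m)\eps^{-2}$. So for small $\eps$ it vanishes, and $E=\{\phi>0\}$ is invariant under $w\mapsto-w$.

If $E$ is a subgraph in direction $(e',e'')$, then $\one_E$ is nonincreasing in both directions $(e',\pm e'')$. If $e'=0$, it is constant along the direction of the graph. This is impossible near a point where the graph passes through $\Omega$. So $e'\neq0$, and $\one_E$ is nonincreasing in direction $(e',0)$. If this happened along a sequence $\eps\to0$, the limit $F$ would violate (b).

\emph{Step 4: bisectors are not subgraphs.} Suppose that along a sequence $\eps\to0$ there are unit vectors $(e',e'')$ with $e'\cdot\nu'+e''\cdot\nu''\geq0$ $\sigma_\eps$-almost everywhere. After rotating $w$, assume $e''=|e''|(1,0,\dots,0)$.

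By Lemma 5, $Y_\eps=\nu''_1/\eps$ is bounded in $L^2(\sigma_\eps)$. Passing to a subsequence, $Y_\eps\sigma_\eps$ converges weakly on $\overline K\times\overline{B^m}$ to $Y\sigma$ with $Y\in L^2(\sigma)$. We may also assume that $(e',\eps|e''|)$, scaled to unit length, converges to $(a,\beta)$. Then
\begin{equation}\label{mono}
a\cdot\nu_F+\beta Y\geq0\qquad\sigma\mbox{-almost everywhere}.
\end{equation}

We compute $Y$ from the first variation. For $\xi\in C_c^\infty(A;\R^2)$, the field $X=(\xi,(\xi\cdot\nabla\log h)w)$ leaves $z$ unchanged. So the flow of $f(z_1)X$ preserves $\Omega$ for every smooth $f$. Let $\kappa_\eps$ be the Lagrange multiplier of $E_\eps$ and $\dv_\Sigma$ the tangential divergence. Since $X\cdot\nabla z_1=0$ and $\nu\cdot\nabla z_1=(Y_\eps-z_1\nabla h\cdot\nu')/h$, stationarity reads
$$\int f(z_1)\big(\dv_\Sigma X-\kappa_\eps X\cdot\nu\big)\,d\sigma_\eps=\int(X\cdot\nu)\,f'(z_1)\,\frac{Y_\eps-z_1\nabla h\cdot\nu'}h\,d\sigma_\eps.$$
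In the limit \eqref{resh}, $\dv_\Sigma X$ becomes $\dv_{\partial F}\xi+m\,\xi\cdot\nabla\log h$, and $X\cdot\nu$ becomes $\xi\cdot\nu_F$. Taking $f=1$ shows that $\kappa_\eps$ tends to the multiplier of $F$. For general $f$, the left side then tends to $\int f\,dz$ times the constrained first variation of $F$, which is zero.

On the right side, extend $\nu_F$ continuously from $\partial F\cap\operatorname{supp}\xi$. By \eqref{resh}, its distance from $\nu'$ in $L^2(\sigma_\eps)$ over $\operatorname{supp}\xi$ tends to $0$. We may thus pass to the limit and obtain
$$\int(\xi\cdot\nu_F)\,f'(z_1)\,\frac{Y-z_1\nabla h\cdot\nu_F}h\,d\sigma=0.$$
As $\xi$ and $f$ are arbitrary, the average of $Y$ over $z_2,\dots,z_m$ equals $z_1\nabla h\cdot\nu_F$. Averaging \eqref{mono} and letting $z_1\to\pm1$ gives
$$a\cdot\nu_F\geq\beta\,|\nabla h\cdot\nu_F|\qquad\mbox{on }\partial F\cap A.$$
By (b), $a=0$. So $\beta=1$, and each component of $\partial F\cap A$ is a whole gradient line. There is at least one, by (a). Along it $\nabla h\cdot\nu_F=0$, so its Euclidean curvature equals its weighted curvature and is constant. Its tangent turns by more than $2\pi$, so it is a closed circle. This is impossible, since $h$ is strictly monotone along it.
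\end{proof}

\subsection{Proof of Theorem 2.}
\begin{proof}
In this proof $p=(x,y,z)\in\R^3$. For small $\tau>0$ consider the tetrahedron
$$T=\{2|x|\leq1+z/\tau,\ 2|y|\leq1-z/\tau\},$$
with vertices $(\pm1,0,\tau)$ and $(0,\pm1,-\tau)$. For $k\in[0,8]$ let
$$\ell_{1,2}=2-k\tau z\pm x,\qquad\ell_{3,4}=2+k\tau z\pm y,\qquad g=-\sum_i\log\ell_i,\qquad N=\lceil\tau^{-3}\rceil.$$
Let $\Omega$ be the interior of the convex polytope
$$\left\{(p,w)\in T\times\R^{4N}:|w_{ij}|\leq\eps\ell_i(p)\mbox{ for }i\leq4,\ j\leq N\right\}.$$
Its marginal on $T$ is proportional to $e^{-Ng}$. Its vertices are the corners of the boxes above the vertices of $T$, because the $\ell_i$ are affine. The maps $x\mapsto-x$, $y\mapsto-y$ and $(x,y,z)\mapsto(y,x,-z)$ permute the $\ell_i$ and so lift to isometries of $\Omega$. Together with sign changes of the $w_{ij}$, they act transitively on the vertices.

Let $U$ be any limit from Lemma 3. We study it as $\tau\to0$, uniformly in $k$. In the variables $(\sqrt Nx,\sqrt Ny,z/\tau)$, the normalized marginal converges in $L^1$ to a Gaussian times the uniform density on $[-1,1]$; here we use $N\tau^4\to0$. The test function $\sin(\pi z/2\tau)$ has mean zero by symmetry, so $\lambda\tau^2\leq\pi^2/4+o(1)$.

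Let $p(s)$ be the gradient flow of $g$ constrained to $T$, meaning that $-\dot p-\nabla g(p)$ lies in the outer normal cone of $T$. Since $(0,0,z)\in T$,
$$\frac d{ds}(x^2+y^2)\leq-2(xg_x+yg_y)\leq-\frac12(x^2+y^2).$$
At time $s_0=\log^2\tau$, every trajectory is thus within $o(\tau)$ of the $z$-axis.

Let $X_t$ be the diffusion with generator $\Delta-N\nabla g\cdot\nabla$, reflected in $T$ \cite{Ta} and started at $p(0)$. It\^o's formula and the convexity of $g$ and $T$ give $\mathbb E|X_t-p(Nt)|^2\leq6t$. Also $U(p(0))=e^{\lambda t}\,\mathbb EU(X_t)$. Take $t=s_0/N$, so that $\lambda t\to0$. Since $U$ is $\sqrt\lambda$-Lipschitz,
\begin{equation}\label{transport}
U(p(0))=U(0,0,z(s_0))+o(1)\qquad\mbox{uniformly on }T.
\end{equation}
In particular, every limit of the functions $\zeta\mapsto U(0,0,\tau\zeta)$ has supremum norm $1$. In the rescaled variables, the horizontal derivatives of $U$ are at most $\sqrt{\lambda/N}\to0$. Testing \eqref{weak} with functions of $z/\tau$ shows that the limit is a Neumann eigenfunction on $[-1,1]$ of mean zero, with eigenvalue at most $\pi^2/4$. After a choice of sign,
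$$U(0,0,z)=\sin(\pi z/2\tau)+o(1).$$

Now start the flow at the vertex $v=(1,0,\tau)$. By symmetry it stays in the triangle $T\cap\{y=0\}$. If $k=0$, it moves along the top edge, and \eqref{transport} gives $U(v)=1+o(1)$. If $k=8$, then on this triangle
$$g_x=\frac{2x}{4-x^2}+O(\tau^2),\qquad\frac{g_z}\tau=\frac{8x^2}{4-x^2}+O(\tau^2).$$
So $Q=z/\tau-2x^2$ has derivative $O(\tau^2)$ along the unconstrained flow. The constraint at the top edge can only lower $Q$. On the two other edges, which contain $v$, we have $Q=2|x|-1-2x^2\leq-1/2$. Hence $z(s_0)/\tau\leq-1/2+o(1)$, and $U(v)\leq-1/\sqrt2+o(1)$.

Fix a small $\tau$, and then a small $\eps$. By Lemma 3 and compactness in $k$, no first eigenfunction of $\Omega$ vanishes at the point $o=((0,0,\tau),0)$, for any $k\in[0,8]$. Thus $\mu$ is simple, and we normalize $\phi(o)=1$. By simplicity and Lemma 2, the value of $\phi$ at a vertex above $v$ is continuous in $k$. It is positive for $k=0$ and negative for $k=8$, so it vanishes for some $k$. Every isometry of $\Omega$ maps $\phi$ to $\pm\phi$, so $\phi$ then vanishes at all vertices.

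An open half-space meeting $\Omega$ contains a vertex. If $\phi$ had one sign near that vertex, Harnack's inequality for the Neumann problem would make it vanish nearby. This contradicts analyticity.
\end{proof}

\subsection{Proof of Theorem 3.}
\begin{proof}
Normalize so that $\phi(x)=\max\phi=1$, and assume $L>0$. Let $S$ be the cross-section through $x$ orthogonal to the first axis. We claim that
\begin{equation}\label{tip}
\phi\geq1-\eta\mbox{ on }S,\quad0<\eta\leq\tfrac12\qquad\Longrightarrow\qquad L^2\leq4n\eta/\mu.
\end{equation}
On each side of $S$ pick a point $x_\pm\in\overline\Omega$ with extreme first coordinate, and set
$$f_\pm(y)=(1-\eta)\Big(1+\frac\mu{2n}\big(L^2-|y-x_\pm|^2\big)_+\Big).$$
Let $W_\pm$ equal $(f_\pm-\phi)_+$ on that side and $0$ on the other. It lies in $H^1$, since $f_\pm=1-\eta$ on $S$. Convexity gives $\partial_\nu f_\pm\leq0$, and integration by parts yields $q(W_\pm)=q(f_\pm,W_\pm)<0$ unless $W_\pm=0$. If both were nonzero, a combination of mean zero would have $q<0$. So one of them vanishes, and at that tip $(1-\eta)(1+\mu L^2/2n)\leq1$. This proves \eqref{tip}.

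An isotropic convex body lies in the ball of radius $n+1$ \cite[Theorem 4.1]{KLS}. Using the first coordinate as a test function, we get
\begin{equation}\label{length}
L\leq(n+1)/\sqrt\mu.
\end{equation}

Suppose $\|\phi\|_\infty=1$. By Lemma 2, $\arccos\phi$ is $\sqrt\mu$-Lipschitz, so $\phi\geq1-2\mu r^2$ on $S$. If $\mu r^2\leq1/4$, then \eqref{tip} gives $L\leq\sqrt{8n}\,r$. Otherwise \eqref{length} applies. In both cases $L\leq2(n+1)r$.

In general we use the Li--Yau inequality for convex domains \cite{LY}: for $f\geq0$ and $0<t<s$,
$$P_tf(y)\leq(s/t)^{n/2}e^{|x-y|^2/4(s-t)}P_sf(x).$$
Take $f=1-\phi$, $t=nr^2$, $s=(n+1)r^2$ and $y\in S$. Then $1-e^{-\mu t}\phi(y)\leq\eta$ with $\eta=5(n+1)\mu r^2$. Use \eqref{tip} if $\eta\leq1/2$ and \eqref{length} otherwise. In both cases $L\leq4(n+1)^{3/2}r$.

If $\Omega=-\Omega$, every first eigenfunction is odd, so that $\max\phi=\|\phi\|_\infty$. This is due to Klartag \cite{Kl} for smooth domains; here is the general case. Suppose $\phi$ is an even first eigenfunction. The $\partial_i\phi$ have mean zero and $\sum_iq(\partial_i\phi)\leq0$, so they lie in the first eigenspace. This gives the contradiction
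$$0=\sum_i\big(q(\partial_i\phi,x_i\phi)-q(\phi,x_i\partial_i\phi)\big)=\int\big(\phi\Delta\phi-|\nabla\phi|^2\big)=-2\mu\int\phi^2.$$

For sharpness, take the double cone
$$\Omega=\left\{(s,y,z)\in\R\times\R\times\R^{n-2}:10|s|/n+\max(|y|,2|z|)<1\right\},\qquad r=\sqrt5/2.$$
The test function $y$ gives $\mu\leq6$. A function odd in some $z_i$ has Rayleigh quotient at least $\pi^2$. By Hardy's inequality along rays from the apexes, a function odd in $s$ has quotient at least $(n-2)^2/(n/5+4)^2$, which exceeds $6$ for large $n$. Decomposing by parity, we see that every first eigenfunction is odd in $y$. Lemma 2 gives $|\phi|\leq\sqrt6\,|y|\,\|\phi\|_\infty$. So the extrema have $|y|\geq1/\sqrt6$, and $L\geq n/(10\sqrt6)\geq nr/30$.
\end{proof}

\section{Remarks on the Hot Spots conjecture}
Our examples need a large dimension, which we have not estimated. They do not decide the Hot Spots conjecture for convex domains in $\R^3$, nor the graph property there. They do show that no argument valid in all dimensions can rest on the nodal set being a graph.

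Theorem 1 does not exclude a Two Hyperplane statement for symmetric bodies with a constant $b_n>0$ depending on the dimension. It shows that such a constant must be exponentially small. By Theorem 2, the analogue for nodal domains of bodies without central symmetry fails for every positive constant.

The examples are consistent with the conjecture of \cite{KLS}. By Lemmas 4 and 5, a hyperplane bisects our domains with area within a factor $1+o(1)$ of the minimum. The spiral lives where there is almost no volume, and that is also where the hot spots of a high-dimensional body are to be found. It is natural to ask whether the Two Hyperplane Conjecture becomes true when the inclusions are only required up to a small fraction of the volume.

\end{document}
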